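\documentclass[a4paper,twoside]{amsart}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage[british]{babel}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{enumerate}
\usepackage{lmodern}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathbb{F}}

\theoremstyle{definition}
\newtheorem{thmA}{Theorem}
\renewcommand{\thethmA}{\Alph{thmA}}
\newtheorem{corA}[thmA]{Corollary}
\newtheorem{thm}{Theorem}[section]
\newtheorem{dfn}[thm]{Definition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prp}[thm]{Proposition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{qst}[thm]{Question}

\title{Hyperbolic groups and higher property (T)}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
A group has property $[\mathrm{T}_n]$ if its cohomology with coefficients in any unitary representation vanishes in degrees $1,\dots,n$. Cocompact lattices in $\mathrm{F}_4^{-20}$ are hyperbolic and have $[\mathrm{T}_3]$. We prove that there are infinite hyperbolic groups with $[\mathrm{T}_n]$ for every $n$. Our groups are torsion-free of cohomological dimension $n+1$, and the vanishing can be arranged for isometric representations on any given uniformly curved Banach space.

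The groups are fundamental groups of finite flag complexes that have no short induced cycles and whose links have an almost optimal $L^2$-spectral gap. We construct such complexes in all dimensions from finite $p$-groups of functions on coloured trees.

The same complexes show that Cohen--Macaulay quadratic monomial ideals with linear syzygies for any given number of steps can have arbitrarily large regularity.
\end{abstract}

\maketitle

\section{Introduction and main results}

\subsection{Introduction}
By the Delorme--Guichardet theorem, a countable group $\Gamma$ has Kazhdan's property (T) exactly when $H^1(\Gamma,\pi)=0$ for all unitary representations $\pi$. Following Bader and Sauer \cite{BS1}, we say that $\Gamma$ has property $[\mathrm{T}_n]$ if
\[
  H^j(\Gamma,\pi)=0 \quad\text{for all unitary representations $\pi$ and all } 1\leq j\leq n .
\]
This is a strong form of rigidity. It forces the Betti numbers $b_1,\dots,b_n$ of all subgroups of finite index to vanish. For finitely presented groups, $[\mathrm{T}_2]$ implies stability with respect to the Frobenius norm \cite{DGLT}. A survey can be found in \cite{BS2}.

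For large $n$, the standard examples come from higher rank. The first ones are cocompact lattices acting on affine buildings, for which the vanishing goes back to Garland \cite{Ga}. His method, which derives it from a spectral gap in the links, was extended to other buildings by Dymara and Januszkiewicz \cite{DJ}. For lattices in simple Lie groups, vanishing below the rank (in the absence of invariant vectors) was proved for unitary coefficients in \cite{BS1}, and recently for $L^q$-coefficients in \cite{BBBS}.

Property (T) itself is not confined to higher rank. On the contrary, it is typical among hyperbolic groups in the sense of random groups of high enough density (see \cite{Zu}, and \cite{Op3} for recent progress). The picture is very different in higher degrees. Infinite random groups in the density model have $b_2>0$, so they already fail $[\mathrm{T}_2]$. Cocompact lattices in the rank one group $\mathrm{F}_4^{-20}$ have $[\mathrm{T}_3]$ (see \cite{BS1,BS2}). Garland's method for complexes modelled on compact hyperbolic Coxeter simplices cannot go beyond degree $3$ either, because such simplices have dimension at most $4$. We know of no earlier example of an infinite hyperbolic group with $[\mathrm{T}_4]$.

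This leaves the following problem: \emph{Are there infinite hyperbolic groups with property $[\mathrm{T}_n]$ for every $n$?} In this article, we show that there are.

\subsection{Statement of the main results}
Our main result is the following.

\begin{thmA}\label{thm:unitary}
For every $d\geq 2$, there is a torsion-free hyperbolic group of cohomological dimension $d$ with property $[\mathrm{T}_{d-1}]$.
\end{thmA}

The groups satisfy $H^d(\Gamma,\C)\neq 0$, so the range of degrees cannot be enlarged.

De Laat and de la Salle \cite{LS} showed how to obtain fixed points on Banach spaces from purely Hilbertian information. If the Markov operators of the links are very small on $L^2$, they remain small on vector-valued spaces, and a local averaging procedure then converges geometrically. We use this idea in all degrees below $d$. It applies to the uniformly curved spaces of Pisier, which include the commutative and non-commutative $L^q$-spaces with $1<q<\infty$. These spaces are defined by means of a modulus $\Delta_E$, which we recall in Section \ref{subsec:curved}.

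\begin{thmA}\label{thm:banach}
Let $d\geq 2$. There are torsion-free hyperbolic groups $\Gamma_p$ of cohomological dimension $d$, indexed by the primes $p>d+1$, with the following property. For every uniformly curved Banach space $E$, there is a $p_0$ such that
\[
  H^j(\Gamma,\pi)=0 \qquad (1\leq j\leq d-1)
\]
whenever $p\geq p_0$, $\Gamma$ has finite index in $\Gamma_p$, and $\pi$ is an isometric representation of $\Gamma$ on $E$. The number $p_0$ depends only on $d$ and on an upper bound for $\Delta_E$ that tends to $0$ at $0$.
\end{thmA}

The dependence on $E$ cannot be avoided, since every non-elementary hyperbolic group has $H^1(\Gamma,\ell^q(\Gamma))\neq0$ for large $q$ \cite{BP}.

The difficulty lies in finding complexes whose links have a large spectral gap and are at the same time sparse enough to force negative curvature. A simplicial complex is called $k$-large if it is flag and has no induced cycle of length $\ell$ with $4\leq \ell<k$. We prove that there are $k$-large high-dimensional expanders for every $k$ and in every dimension.

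\begin{thmA}\label{thm:complexes}
Let $d\geq2$, $k\geq7$ and $\varepsilon\in(0,1)$. There are arbitrarily large finite $k$-large complexes $Y$ of pure dimension $d$, with uniformly bounded vertex degrees, such that the following holds. If $L$ is either $Y$ or the link of a simplex of $Y$, and $m=\dim L\geq1$, then
\begin{enumerate}[(i)]
\item the Markov operator of $L$ has $1$ as a simple eigenvalue, and its other eigenvalues lie in $\{-\frac1m\}\cup[-\varepsilon,\varepsilon]$;
\item the reduced cohomology $\widetilde H^j(L;\Q)$ is non-zero exactly for $j=m$.
\end{enumerate}
\end{thmA}

We give two applications. A group $\Gamma$ is called $q$-Schatten stable if for all maps $\varphi_n\colon\Gamma\to \mathrm{U}(k_n)$ with $\|\varphi_n(gh)-\varphi_n(g)\varphi_n(h)\|_q\to0$ for all $g,h$, there are homomorphisms $\rho_n\colon\Gamma\to\mathrm{U}(k_n)$ with $\|\varphi_n(g)-\rho_n(g)\|_q\to0$ for all $g$. Here $\|\cdot\|_q$ is the unnormalized Schatten norm.

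\begin{corA}\label{cor:stable}
For all $d\geq3$ and $1<q_0\leq q_1<\infty$, there is a hyperbolic group of cohomological dimension $d$ with property (T) that is $q$-Schatten stable for every $q\in[q_0,q_1]$.
\end{corA}

The second application concerns commutative algebra. A graded quotient of a polynomial ring has property $N_r$ if its ideal is generated by quadrics and its minimal free resolution is linear for the first $r$ steps. Constantinescu, Kahle and Varbaro \cite{CKV1,CKV2} proved that Stanley--Reisner rings with $N_r$, $r\geq2$, can have arbitrarily large Castelnuovo--Mumford regularity, whereas the Gorenstein ones have regularity at most $4$. In the intermediate Cohen--Macaulay case, they obtained a doubly logarithmic bound in the number of variables, which leaves open whether there is an absolute bound. There is none.

\begin{corA}\label{cor:CM}
For all $r,d\geq2$, there is a Cohen--Macaulay Stanley--Reisner ring over $\Q$ with property $N_r$ and regularity $d+1$.
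\end{corA}

\subsection{Relation to other work}
Januszkiewicz and \'Swi\k{a}tkowski \cite{JS} constructed $k$-large pseudomanifolds and hyperbolic groups of all dimensions from finite groups with many retractions (see also \cite{Os}). These constructions do not provide the spectral gap that we need. Coset complexes of groups generated by root subgroups do have such a gap \cite{EJ,KO}, but in high dimension the commutation relations produce induced squares. In dimension $2$, both features were combined by Caprace, Conder, Kaluba and Witzel \cite{CCKW}. Their hyperbolic Kac--Moody--Steinberg groups are the closest predecessors of our groups.

The new part of this article is Section \ref{sec:trees}. The property proved in Theorem \ref{thm:acyclic} is essentially Otto's coset acyclicity \cite{Ot}. From his work we also take the idea of gluing pieces in a chain so that the new configurations consist of parts with fewer generators. Otto glues Cayley graphs, which gives no control on the spectral gap. We glue trees that index polynomial functions on the group, and this keeps the nilpotency class bounded independently of $p$. The product that we use is of the type introduced by Butcher \cite{Bu}, and the edge reversal relation is familiar from the graph coalgebras of Sinha and Walter \cite{SW}.

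The estimates in Sections \ref{sec:gaps} and \ref{sec:vanishing} are variants of known ones, and we prove them in order to be self-contained. Oppenheim \cite{Op1,Op2} used angles between projections, together with Pisier's results, to prove vanishing theorems with Banach coefficients for groups acting on buildings. Lemma \ref{lem:product} and Theorem \ref{thm:exact} are close to his results. Estimates like Proposition \ref{prp:nilpotent} are due to Ershov and Jaikin-Zapirain \cite{EJ} in class $2$, and to Caprace and Kassabov \cite{CK} in higher class.

\subsection{Organization of the article}
Section \ref{sec:prelim} fixes the notation and states the two results from \cite{JS} that we need. Section \ref{sec:gaps} contains the spectral gap estimates, and Section \ref{sec:vanishing} turns them into vanishing of cohomology. The finite groups and their complexes are constructed in Section \ref{sec:trees}, which does not depend on the two preceding sections. The main results are proved in Section \ref{sec:proofs}.

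\section{Preliminaries on Banach spaces and simplicial complexes}\label{sec:prelim}

\subsection{Uniformly curved spaces}\label{subsec:curved}
All Banach spaces are complex. For a Banach space $E$ and $\varepsilon>0$, let
\[
  \Delta_E(\varepsilon)=\sup\|T\otimes\mathrm{id}_E\|_{B(\ell^2(\Omega;E))}.
\]
The supremum runs over all finite sets $\Omega$ and all $\Omega\times\Omega$ matrices $T$ of norm at most $1$ on $\ell^1(\Omega)$ and on $\ell^\infty(\Omega)$, and of norm at most $\varepsilon$ on $\ell^2(\Omega)$. If $E$ is uniformly curved in the sense of Pisier \cite{Pi}, then $\Delta_E(\varepsilon)\to0$ as $\varepsilon\to0$. (His definition is the same condition with arbitrary measure spaces in place of finite sets.) This is the only property that we use.

Hilbert spaces satisfy $\Delta_E(\varepsilon)\leq\varepsilon$, and all Banach spaces satisfy $\Delta_E(\varepsilon)\leq1$ by the Schur test. Therefore, if $E=(E_0,E_1)_\theta$ is a complex interpolation space and $E_1$ is a Hilbert space, then
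\begin{equation}\label{eq:interpolation}
  \Delta_E(\varepsilon)\leq\varepsilon^\theta .
\end{equation}
For $L^q$-spaces and Schatten classes, this holds with $\theta=2\min(\frac1q,1-\frac1q)$. It is clear from the definition that a common upper bound for the moduli of a family of spaces is also an upper bound for the moduli of their $\ell^2$-sums and ultraproducts.

\subsection{Large complexes}
A simplicial complex is flag if every finite set of pairwise adjacent vertices spans a simplex. A cycle in the $1$-skeleton is induced if no two non-consecutive vertices of it are adjacent. The links of a $k$-large complex are $k$-large. Hence the universal cover of a connected $k$-large complex is $k$-systolic in the terminology of \cite{JS}, and Theorems 2.1 and 4.1 of that article give the following.

\begin{thm}[\cite{JS}]\label{thm:JS}
The universal cover of a finite connected $7$-large complex is contractible, and its $1$-skeleton is Gromov hyperbolic.
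\end{thm}

Let $L$ be a finite complex of pure dimension $m\geq1$. Its Markov operator is the transition operator of the following random walk on the vertices: choose uniformly an $m$-simplex containing the current vertex, and move to a uniformly chosen other vertex of that simplex.

\section{Averaging operators and spectral gaps}\label{sec:gaps}

Let $\pi$ be an isometric representation of a group on a Banach space $E$. For a finite subgroup $H$, the operator $P_H=\frac1{|H|}\sum_{h\in H}\pi(h)$ is a projection of norm at most $1$ onto the $H$-invariant vectors. If two subgroups $U$ and $V$ generate a finite group, we set
\[
  \alpha_\pi(U,V)=\|P_UP_V-P_{\langle U,V\rangle}\| .
\]
We write $\alpha(U,V)$ for this number when $\pi$ is the regular representation of $\langle U,V\rangle$ on $\ell^2$. It is the norm of the Markov operator of the bipartite coset graph of $U$ and $V$, restricted to the functions with mean zero on both sides.

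\subsection{From Hilbert spaces to uniformly curved spaces}
The geometry of $E$ enters only through the next lemma (compare \cite[Section 5]{LS}).

\begin{lem}\label{lem:transfer}
If $\alpha(U,V)\leq\varepsilon$, then $\alpha_\pi(U,V)\leq2\Delta_E(\frac\varepsilon2)$ for every isometric representation $\pi$ on $E$. In particular, $\alpha_\pi(U,V)\leq\varepsilon$ if $\pi$ is unitary.
\end{lem}
\begin{proof}
Let $H=\langle U,V\rangle$, and let $T$ be the operator $\frac12(P_UP_V-P_H)$ in the right regular representation of $H$. It has norm at most $1$ on $\ell^1(H)$ and $\ell^\infty(H)$, and at most $\frac\varepsilon2$ on $\ell^2(H)$. The map $v\mapsto|H|^{-1/2}(\pi(h)v)_{h\in H}$ embeds $E$ isometrically into $\ell^2(H;E)$ and intertwines $\pi$ with right translation. Hence $\alpha_\pi(U,V)\leq2\|T\otimes\mathrm{id}_E\|$.
\end{proof}

\subsection{From pairs to families of subgroups}

\begin{lem}\label{lem:product}
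Let $H_1,\dots,H_r$ be subgroups, not necessarily distinct, that generate a finite group $H$. Let $\pi$ be an isometric representation of $H$ such that $\alpha_\pi(H_i,H_j)\leq\delta$ for all $i,j$. Then
\[
  \|P_{H_1}\cdots P_{H_r}-P_H\|\leq64r^2\delta .
\]
\end{lem}
\begin{proof}
The left-hand side is at most $2$, so we may assume that $\delta\leq\frac1{32r}$. Write $P_i=P_{H_i}$, $P_{ij}=P_{\langle H_i,H_j\rangle}$, $T=P_1\cdots P_r$ and $D(v)=\max_i\|v-P_iv\|$.

The vector $w=v-P_{ij}v$ satisfies $w=(v-P_iP_jv)+(P_iP_j-P_{ij})w$. Thus $\|w\|\leq2D(v)+\delta\|w\|$, and so $\|w\|\leq4D(v)$. The commutator $[P_i,P_j]$ has norm at most $2\delta$ and takes the same value on $v$ and $w$. Since $(1-P_j)P_i=P_i(1-P_j)+[P_i,P_j]$, we obtain
\begin{equation}\label{eq:defect}
  \|(1-P_j)P_iv\|\leq\|(1-P_j)v\|+8\delta D(v).
\end{equation}
In particular, $D(P_iv)\leq(1+8\delta)D(v)$. As $(1+8\delta)^r\leq2$, all vectors $v'=P_i\cdots P_rv$ satisfy $D(v')\leq2D(v)$. Starting from $(1-P_j)P_j\cdots P_rv=0$ and applying \eqref{eq:defect} to the remaining factors, we find
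\[
  D(Tv)\leq\vartheta D(v),\qquad\text{where }\vartheta=16r\delta\leq\tfrac12 .
\]
The operator $T$ is the average of $\pi$ against a probability measure on $H$ whose support generates $H$ and contains the identity. Hence $T^n\to P_H$. Using $\|v-Tv\|\leq rD(v)$ and $D(v)\leq2\|v\|$, we conclude that
\[
  \|Tv-P_Hv\|\leq\sum_{n\geq1}rD(T^nv)\leq4r\vartheta\|v\| .\qedhere
\]
\end{proof}

\subsection{Spectral gap for nilpotent groups}
For a prime $p$, let $\varepsilon_c(p)$ be the supremum of $\alpha(U,V)$ over all pairs of subgroups of order $p$ in finite $p$-groups of nilpotency class at most $c$.

\begin{prp}\label{prp:nilpotent}
For every $c\geq1$, we have $\varepsilon_c(p)\to0$ as $p\to\infty$.
\end{prp}
\begin{proof}
Clearly $\varepsilon_1(p)=0$. Let $c\geq2$ and $p>c$, and let $H$ be a finite $p$-group of class at most $c$ generated by subgroups $U=\langle u\rangle$ and $V=\langle v\rangle$ of order $p$. The conjugates $V_s=u^sVu^{-s}$, $s\in\F_p$, generate a normal subgroup $N$, and $H=UN$.

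Write $\gamma_j$ for the lower central series. We have $N\subset V[H,H]$ and $V$ is abelian, so $[N,N]\subset\gamma_3(H)$. It follows that $\gamma_c(N)\subset\gamma_{c+1}(H)=1$. Therefore $\alpha(V_s,V_t)\leq\varepsilon_{c-1}(p)$ for all $s,t$.

We claim that $V_{s_1},\dots,V_{s_c}$ generate $N$ whenever $s_1,\dots,s_c$ are distinct. It suffices to check this in the Frattini quotient of $N$, which is a vector space over $\F_p$. On it, conjugation by $u$ has the form $1+S$ with $S^c=0$. So the image of $u^svu^{-s}$ is $\sum_{j<c}\binom sjS^j\bar v$, a polynomial in $s$ of degree less than $c$. By Lagrange interpolation, its values at $c$ distinct points span all its values. This proves the claim.

In the regular representation of $H$, consider the self-adjoint operator $A=\frac1p\sum_sP_{V_s}$. The operator $(A-P_N)^c=A^c-P_N$ is the average of $P_{V_{s_1}}\cdots P_{V_{s_c}}-P_N$ over all $c$-tuples. The proportion of tuples with a repetition is at most $\frac{c^2}{2p}$, and Lemma \ref{lem:product} applies to the others. Hence
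\[
  \|A-P_N\|^c\leq64c^2\varepsilon_{c-1}(p)+\frac{c^2}p .
\]
Finally, $P_UP_VP_U=P_UAP_U$ and $P_H=P_UP_NP_U$, so that
\[
  \alpha(U,V)^2=\|P_UP_VP_U-P_H\|\leq\|A-P_N\| .
\]
Thus $\varepsilon_c(p)^{2c}\leq64c^2\varepsilon_{c-1}(p)+c^2/p$, and the result follows by induction on $c$.
\end{proof}

\section{From spectral gaps to vanishing of cohomology}\label{sec:vanishing}

Let $I$ be a set with $d+1$ elements, and let $(X_i)_{i\in I}$ be subgroups of a group $\Lambda$. Suppose that $\Lambda_J=\langle X_i: i\in J\rangle$ is finite for every $J\subsetneq I$. For an isometric representation $\pi$ of $\Lambda$ on $E$, let $C^j(\pi)$ be the space of alternating maps $\varphi\colon I^{j+1}\to E$ such that $\varphi(\sigma)$ is $\Lambda_{I\setminus\sigma}$-invariant for every $\sigma$. Here a tuple is identified with the set of its entries when convenient. With the supremum norm and the differential
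\[
  (\partial\varphi)(i_0,\dots,i_{j+1})=\sum_{a}(-1)^a\varphi(i_0,\dots,\widehat{i_a},\dots,i_{j+1}),
\]
the spaces $C^j(\pi)$, $j\geq0$, form a complex of Banach spaces.

\begin{thm}\label{thm:exact}
There is a $\delta_d>0$, depending only on $d$, such that the following holds. If $\alpha_\pi(X_i,X_{i'})\leq\delta_d$ for all $i,i'\in I$, then $C^\bullet(\pi)$ is exact in degrees $1,\dots,d-1$.
\end{thm}
\begin{proof}
We may assume that $d\geq2$. Let $\delta=\max\alpha_\pi(X_i,X_{i'})$ and $P_i=P_{X_i}$. The constants in the notation $O(\cdot)$ below depend only on $d$.

Fix an order on $I$. For $K\subset I$, let $Q_K$ be the ordered product over $i\in I$ whose $i$-th factor is $1-P_i$ if $i\in K$, and $P_i$ otherwise. Then $\sum_KQ_K=1$. Since $\|[P_i,P_{i'}]\|\leq2\delta$, we have
\begin{equation}\label{eq:Q}
  \|Q_KP_i\|=O(\delta)\ \text{ if } i\in K,\qquad \|P_iQ_K-Q_K\|=O(\delta)\ \text{ if } i\notin K .
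\end{equation}
For every $K\neq I$, choose $i_K\in I\setminus K$.

Let $\varphi\in C^j(\pi)$ be a cocycle of norm $1$, where $1\leq j\leq d-1$. For $\tau\in I^j$, set
\[
  \psi_0(\tau)=\sum_{K\neq I}Q_K\varphi(i_K,\tau),\qquad\psi(\tau)=P_{\Lambda_{I\setminus\tau}}\psi_0(\tau).
\]
Then $\psi\in C^{j-1}(\pi)$. Because $\partial\varphi=0$, each map $\tau\mapsto\varphi(i_K,\tau)$ has differential $\varphi$. Hence $\partial\psi_0=\varphi-Q_I\varphi$. Every $\sigma\in I^{j+1}$ omits some $i\in I$, and then $\varphi(\sigma)=P_i\varphi(\sigma)$. So $\|Q_I\varphi\|=O(\delta)$ by \eqref{eq:Q}.

We now compare $\psi$ and $\psi_0$ term by term. If $K\not\subset\tau$, take $i\in K\setminus\tau$. Then $i\neq i_K$, so $P_i$ fixes $\varphi(i_K,\tau)$, and the term indexed by $K$ has norm $O(\delta)$. If $K\subset\tau$, then Lemma \ref{lem:product} and \eqref{eq:Q} give
\[
  \|P_{\Lambda_{I\setminus\tau}}Q_K-Q_K\|\leq\Big\|\Big(\prod_{i\notin\tau}P_i\Big)Q_K-Q_K\Big\|+O(\delta)=O(\delta).
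\]
It follows that $\|\psi-\psi_0\|=O(\delta)$, and hence $\|\varphi-\partial\psi\|=O(\delta)$.

Consequently, if $\delta$ is small enough, then for every cocycle $\varphi\in C^j(\pi)$ there is a $\psi\in C^{j-1}(\pi)$ with $\|\psi\|=O(\|\varphi\|)$ and $\|\varphi-\partial\psi\|\leq\frac12\|\varphi\|$. The error $\varphi-\partial\psi$ is again a cocycle. Repeating the construction and summing the resulting geometric series, we obtain a primitive of $\varphi$.
\end{proof}

\section{Coloured trees and large coset complexes}\label{sec:trees}

In this section, we fix a prime $p$ and integers $d\geq2$, $k\geq7$ and $M\geq k^d$. We set $I=\{0,\dots,d\}$ and
\[
  c_s=k^{s-1}\quad(1\leq s\leq d),\qquad c_{d+1}=M .
\]
Thus $c_1=1$ and $c_s\geq kc_{s-1}$.

\subsection{A group of functions on forests}
By a forest we mean a finite graph without cycles in which every edge is oriented and every vertex $v$ has a colour $\kappa(v)\in I$. Forests are considered up to isomorphism, and $|F|$ is the number of vertices of $F$. A tree is a non-empty connected forest.

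\begin{dfn}
A forest is \emph{admissible} if, for every $s\geq1$, each connected subgraph in which exactly $s$ colours occur has at most $c_s$ vertices.
\end{dfn}

Admissibility does not depend on the orientation, and it passes to subgraphs and to disjoint unions. Since $c_1=1$, adjacent vertices of an admissible forest have different colours. There are only finitely many admissible trees.

A map $\phi$ from the vertices of $F$ to $\{1,\dots,\ell\}$ is called monotone if $\phi(u)\leq\phi(v)$ for every edge $u\to v$. We write $F^\phi_j$ for the subforest induced on $\phi^{-1}(j)$. Let $R$ be the space of all functions from the set of admissible forests to $\F_p$. The case $\ell=2$ of the formula
\begin{equation}\label{eq:product}
  (f_1\cdots f_\ell)(F)=\sum_{\phi\text{ monotone}}f_1(F^\phi_1)\cdots f_\ell(F^\phi_\ell)
\end{equation}
defines a product on $R$. Both ways of bracketing a triple product give the case $\ell=3$. So $R$ is an associative algebra, and \eqref{eq:product} holds for all $\ell$. The unit of $R$ is the indicator function of the empty forest.

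For $i\in I$ and $t\in\F_p$, define $x_i(t)\in R$ by
\[
  x_i(t)(F)=\begin{cases}t^{|F|}&\text{if all vertices of $F$ have colour $i$,}\\0&\text{otherwise,}\end{cases}
\]
with $0^0=1$. An admissible forest with only one colour has no edges. Hence $x_i(s)x_i(t)=x_i(s+t)$ by the binomial formula, and $X_i=\{x_i(t):t\in\F_p\}$ is a group of order $p$. For $J\subset I$, let $G_J$ be the subgroup of $R^\times$ generated by the $X_i$ with $i\in J$, and let $G=G_I$.

\begin{lem}\label{lem:basic}
Let $g\in G$, and let $F$ and $F'$ be admissible forests.
\begin{enumerate}[(i)]
\item We have $g(\emptyset)=1$ and $g(F\sqcup F')=g(F)g(F')$.
\item If $F^e$ and $F\setminus e$ are obtained from $F$ by reversing and by deleting an edge $e$, respectively, then $g(F)+g(F^e)=g(F\setminus e)$.
\item If $g\in G_J$ and $g(F)\neq0$, then all colours of $F$ lie in $J$.
\item There are retractions $r_J\colon G\to G_J$ with $r_Ar_B=r_{A\cap B}$. In particular, $G_A\cap G_B=G_{A\cap B}$.
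\item For $J\neq\emptyset$, the group $G_J$ is a finite $p$-group of nilpotency class at most $c_{|J|}$.
\end{enumerate}
\end{lem}
\begin{proof}
If $g=x_{i_1}(t_1)\cdots x_{i_\ell}(t_\ell)$, then by \eqref{eq:product},
\begin{equation}\label{eq:word}
  g(F)=\sum_\phi\prod_vt_{\phi(v)},
\end{equation}
where $\phi$ runs over the monotone maps with $i_{\phi(v)}=\kappa(v)$ for all vertices $v$. This gives (i) and (iii). A map with $i_{\phi(v)}=\kappa(v)$ for all $v$ takes different values at the two ends of $e$. It is therefore compatible with exactly one orientation of $e$, which gives (ii).

For $f\in R$, let $(r_Jf)(F)=f(F)$ if all colours of $F$ lie in $J$, and $(r_Jf)(F)=0$ otherwise. Then $r_J$ is an algebra endomorphism of $R$. It fixes $X_i$ pointwise for $i\in J$ and maps $X_i$ to $1$ for $i\notin J$. This gives (iv).

By (i), an element of $G$ is determined by its values on trees, so $G$ is finite. Let $R_n$ be the ideal of functions that vanish on all forests with fewer than $n$ vertices. Since $R_mR_n\subset R_{m+n}$ and $G\subset1+R_1$, we have $\gamma_n(G_J)\subset1+R_n$. For $n=c_{|J|}+1$, an element of $G_J\cap(1+R_n)$ vanishes on all admissible trees by (iii), and so it equals $1$. Thus $G_J$ is nilpotent of class at most $c_{|J|}$. Being generated by elements of order $p$, it is a $p$-group.
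\end{proof}

\subsection{Absence of short coset cycles}
The following theorem is the heart of the article.

\begin{thm}\label{thm:acyclic}
Let $3\leq\ell\leq k$, and let $J_1,\dots,J_\ell\subset I$, with indices read modulo $\ell$. If $g_j\in G_{J_j}$ and $g_1\cdots g_\ell=1$, then $g_j\in G_{J_{j-1}}G_{J_{j+1}}$ for some $j$.
\end{thm}

We first show that trees detect when an element lies outside a product $G_AG_B$.

\begin{dfn}
Let $A,B\subset I$ and $g\in G$. An \emph{$(A,B)$-witness} for $g$ is a triple $(T,u,v)$ with the following properties: $T$ is an admissible tree with $g(T)\neq0$; the vertices $u$ and $v$ of $T$ satisfy $\kappa(u)\notin A$ and $\kappa(v)\notin B$; and the path between them is directed from $u$ to $v$. We allow $u=v$.
\end{dfn}

\begin{lem}\label{lem:witness}
Every $g\in G\setminus G_AG_B$ has an $(A,B)$-witness.
\end{lem}
\begin{proof}
Let $a=r_A(g)^{-1}\in G_A$, $b=r_B(ag)^{-1}\in G_B$ and $h=agb$. Then $h\neq1$ and $r_B(h)=1$. Moreover, $r_A(ag)=1$, and $r_A(b)=1$ because $r_A$ and $r_B$ commute. So $r_A(h)=1$ as well.

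Among the non-empty admissible forests on which $h$ does not vanish, choose one, $T$, with the fewest vertices. By Lemma \ref{lem:basic}(i), $h$ vanishes on every disconnected forest with $|T|$ vertices. In particular, $T$ is a tree, and by Lemma \ref{lem:basic}(ii), reversing an edge of $T$ only changes the sign of $h(T)$. Since $r_A(h)=r_B(h)=1$, there are vertices $u$ and $v$ of $T$ with $\kappa(u)\notin A$ and $\kappa(v)\notin B$. After reversing some edges, we may assume that the path between them is directed from $u$ to $v$.

By \eqref{eq:product}, there is a monotone map $\phi$ from the vertices of $T$ to $\{1,2,3\}$ such that $a(T_1^\phi)\,g(T_2^\phi)\,b(T_3^\phi)\neq0$. By Lemma \ref{lem:basic}(iii), we have $\phi(u)\neq1$ and $\phi(v)\neq3$. Hence $\phi=2$ on the whole path from $u$ to $v$. Let $T'$ be the component of $T_2^\phi$ that contains this path. Then $g(T')\neq0$ by Lemma \ref{lem:basic}(i), so $(T',u,v)$ is a witness.
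\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:acyclic}]
Suppose that $g_j\notin G_{J_{j-1}}G_{J_{j+1}}$ for all $j$. For each $j$, choose a $(J_{j-1},J_{j+1})$-witness $(T_j,u_j,v_j)$ for $g_j$ with $|T_j|$ minimal. Then
\begin{equation}\label{eq:colours}
  \kappa(T_j)\subset J_j,\qquad\kappa(u_j)\notin J_{j-1},\qquad\kappa(v_j)\notin J_{j+1}.
\end{equation}
Let $T$ be the tree obtained from $T_1\sqcup\dots\sqcup T_\ell$ by adding the edges $v_j\to u_{j+1}$ for $1\leq j<\ell$. We will show that $T$ is admissible and that
\begin{equation}\label{eq:value}
  (g_1\cdots g_\ell)(T)=g_1(T_1)\cdots g_\ell(T_\ell).
\end{equation}
The right-hand side is non-zero, so this contradicts $g_1\cdots g_\ell=1$.

Let $S$ be a connected subgraph of $T$ with exactly $s$ colours. If $S$ lies in a single $T_j$, then $|S|\leq c_s$. Otherwise, consider any $T_j$ that meets $S$. Since $S$ is connected and is not contained in $T_j$, it contains $u_{j+1}$ or $v_{j-1}$. By \eqref{eq:colours}, the colour of this vertex is not in $J_j$, so it does not occur in $T_j$. Thus $S\cap T_j$ has at most $s-1$ colours. It is connected, being an intersection of two subtrees of a tree. As $T_j$ is admissible, we get $|S\cap T_j|\leq c_{s-1}$, and therefore
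\[
  |S|\leq\ell c_{s-1}\leq c_s .
\]
So $T$ is admissible.

Now let $\phi$ be a monotone map that contributes a non-zero term to the expansion \eqref{eq:product} of $(g_1\cdots g_\ell)(T)$. The path
\[
  u_1\to\dots\to v_1\to u_2\to\dots\to v_2\to\dots\to u_\ell\to\dots\to v_\ell
\]
is directed, so $\phi$ is non-decreasing along it. By Lemma \ref{lem:basic}(iii) and \eqref{eq:colours}, we have $\phi(u_{j+1})\neq j$ and $\phi(v_j)\neq j+1$ for $1\leq j<\ell$. Starting from $\phi(u_1)\geq1$, we obtain $\phi(u_j)\geq j$ for all $j$ by induction. Starting from $\phi(v_\ell)\leq\ell$, we obtain $\phi(v_j)\leq j$ for all $j$ by descending induction. Hence $\phi=j$ on the path from $u_j$ to $v_j$.

In particular, $\phi$ takes different values at the two ends of each added edge. So the component $T_j'$ of $T_j^\phi$ that contains $u_j$ and $v_j$ is a subtree of $T_j$; here $T_j^\phi$ is, as before, the subforest of $T$ induced on $\phi^{-1}(j)$. By Lemma \ref{lem:basic}(i), we have $g_j(T_j')\neq0$, so $(T_j',u_j,v_j)$ is a witness for $g_j$. By minimality, $T_j'=T_j$. Therefore $\phi$ is the map that equals $j$ on $T_j$ for every $j$. This map is monotone, and its contribution is the right-hand side of \eqref{eq:value}.
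\end{proof}

\subsection{The coset complexes}\label{subsec:coset}
For non-empty $J\subset I$, let $Y_J$ be the following simplicial complex. Its vertices of type $i\in J$ are the cosets $gG_{J\setminus\{i\}}$ with $g\in G_J$, and a set of vertices spans a simplex if the cosets have a common element. We write $Y=Y_I$.

By Lemma \ref{lem:basic}(iv), the simplices with set of types $\sigma\subset J$ correspond to the cosets in $G_J/G_{J\setminus\sigma}$. In particular, $Y_J$ has pure dimension $|J|-1$, and $G_J$ acts simply transitively on its top-dimensional simplices. If $|J|\geq2$, then $Y_J$ is connected, because the top-dimensional simplices $g$ and $gx$ share a vertex for all $x\in X_i$, $i\in J$. For $\sigma\subsetneq I$, intersecting cosets with $G_{I\setminus\sigma}$ identifies the link of the simplex $G_{I\setminus\sigma}$ of $Y$ with $Y_{I\setminus\sigma}$. So every non-empty link of $Y$ is isomorphic to some $Y_J$.

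\begin{prp}\label{prp:large}
The complex $Y$ is $k$-large.
\end{prp}
\begin{proof}
Let $3\leq\ell\leq k$, and let $C_j$ be a left coset of $G_{J_j}$ for each $j$ modulo $\ell$. Suppose that consecutive cosets intersect. We claim that $C_{j-1}\cap C_j\cap C_{j+1}\neq\emptyset$ for some $j$.

Choose $h_j\in C_j\cap C_{j+1}$, and let $g_j=h_{j-1}^{-1}h_j\in G_{J_j}$. Then $g_1\cdots g_\ell=1$. By Theorem \ref{thm:acyclic}, there is a $j$ such that $g_j=ab$ with $a\in G_{J_{j-1}}$ and $b\in G_{J_{j+1}}$. Applying $r_{J_j}$ to this equality, we may assume in addition that $a,b\in G_{J_j}$. Then $h_{j-1}a=h_jb^{-1}$ lies in all three cosets, which proves the claim.

Applied to vertices of $Y$, the claim shows that there is no induced cycle of length between $4$ and $k$. For $\ell=3$, it says that three pairwise intersecting cosets of subgroups $G_J$ have a common element. The same follows for any number $n\geq3$ of pairwise intersecting cosets $C_1,\dots,C_n$, by induction: $C_1\cap C_2$ is again a coset of some $G_J$, and it meets each of $C_3,\dots,C_n$. Hence $Y$ is flag.
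\end{proof}

\begin{rem}\label{rem:size}
For $J\neq I$, the group $G_J$ does not depend on $M$, so neither do the vertex degrees of $Y$. On the other hand, $|G|\to\infty$ as $M\to\infty$. Indeed, let $w=x_0(1)\cdots x_d(1)$, and let $T$ be the directed path with $n(d+1)$ vertices coloured $0,1,\dots,d,0,1,\dots$. If $1\leq n\leq\frac M{d+1}$, then $T$ is admissible and $w^n(T)=1$ by \eqref{eq:word}. So $w^n\neq1$ for all these $n$.
\end{rem}

\section{Proofs of the main results}\label{sec:proofs}

We keep the notation of Section \ref{sec:trees} and assume that $p>d+1$. By Lemma \ref{lem:basic}(v), any two of the groups $X_i$ generate a $p$-group of class at most $c_2=k$. Hence, for all $i,i'\in I$ and every $M$,
\begin{equation}\label{eq:gap}
  \alpha(X_i,X_{i'})\leq\varepsilon_k(p).
\end{equation}
By Proposition \ref{prp:nilpotent}, the right-hand side tends to $0$ as $p\to\infty$.

If $|J|=m+1\geq2$, then $Y_J$ has $|G_J|$ simplices of dimension $m$, and only $\frac{m+1}p|G_J|$ simplices of dimension $m-1$. Therefore,
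\begin{equation}\label{eq:top}
  H^m(Y_J;\Q)\neq0 .
\end{equation}

\begin{proof}[Proof of Theorem \ref{thm:complexes}]
By Proposition \ref{prp:large} and Remark \ref{rem:size}, it suffices to prove (i) and (ii) for $L=Y_J$ with $|J|=m+1\geq2$, when $p$ is large in terms of $d$, $k$ and $\varepsilon$. Let $\pi$ be the right regular representation of $G_J$.

The complex $C^\bullet(\pi)$ associated with $(X_i)_{i\in J}$ is the simplicial cochain complex of $Y_J$ with complex coefficients. So (ii) follows from Theorem \ref{thm:exact}, \eqref{eq:gap}, \eqref{eq:top} and the connectedness of $Y_J$.

For (i), write $\Pi_i=P_{G_{J\setminus\{i\}}}$. A function on the vertices of $Y_J$ is a family $f=(f_i)_{i\in J}$ in $\ell^2(G_J)$ with $\Pi_if_i=f_i$. Its squared norm for the stationary measure is proportional to $\sum_i\|f_i\|^2$, and the Markov operator is given by
\[
  (Af)_i=\frac1m\sum_{i'\neq i}\Pi_if_{i'} .
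\]
On the families of constant functions, $A$ has the simple eigenvalue $1$ and the eigenvalue $-\frac1m$. On the orthogonal complement, we have $P_{G_J}f_i=0$ for all $i$, so the norm of $A$ there is at most $\max_{i\neq i'}\|\Pi_i\Pi_{i'}-P_{G_J}\|$. Apply Lemma \ref{lem:product} to the $m$ subgroups $X_a$ with $a\in J\setminus\{i\}$, to the $m$ subgroups with $a\in J\setminus\{i'\}$, and to the concatenation of these two lists. This bounds the norm by $384m^2\varepsilon_k(p)$, which is less than $\varepsilon$ for large $p$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:banach}]
Take $k=7$ and $M=7^d$, and let $\Gamma_p=\pi_1(Y)$. By Proposition \ref{prp:large} and Theorem \ref{thm:JS}, the group $\Gamma_p$ is hyperbolic and $Y$ is a finite classifying space for it. So $\Gamma_p$ is torsion-free, and its cohomological dimension is $d$ by \eqref{eq:top}.

Let $\Lambda$ be the group of all lifts of elements of $G$ to the universal cover $\widetilde Y$. It contains $\Gamma_p$ with finite index. It preserves types and acts transitively on the simplices with a given set of types. An element of $G$ that fixes a simplex of $Y$ has exactly one lift fixing a given lift of that simplex. So stabilizers of simplices in $\Lambda$ map isomorphically onto the corresponding stabilizers in $G$.

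Fix a lift of the $d$-simplex $1\in G$, and identify $X_i$ with the stabilizer in $\Lambda$ of its face of type $I\setminus\{i\}$. For non-empty $\sigma\subset I$, the stabilizer of the face of type $\sigma$ is then $\Lambda_{I\setminus\sigma}=\langle X_i:i\notin\sigma\rangle$, and it is isomorphic to $G_{I\setminus\sigma}$. Since $d\geq2$, this applies in particular to the group generated by any two $X_i$. So \eqref{eq:gap} also holds in $\Lambda$.

The complex $\widetilde Y$ is contractible and the stabilizers are finite. Hence the simplicial chain complex $C_\bullet(\widetilde Y;\C)$ is a projective resolution of $\C$ over $\C[\Lambda]$. For an isometric representation $\rho$ of $\Lambda$, the complex $\mathrm{Hom}_\Lambda(C_\bullet(\widetilde Y;\C),\rho)$ is the complex $C^\bullet(\rho)$ of Section \ref{sec:vanishing}. Thus $C^\bullet(\rho)$ computes $H^\bullet(\Lambda,\rho)$.

Let $E$ be uniformly curved. Choose $\varepsilon>0$ with $2\Delta_E(\frac\varepsilon2)\leq\delta_d$, and then $p_0$ such that $\varepsilon_7(p)\leq\varepsilon$ for all $p\geq p_0$. Let $p\geq p_0$, let $\Gamma$ have finite index in $\Gamma_p$, and let $\pi$ be an isometric representation of $\Gamma$ on $E$. The coinduced representation $\rho$ of $\Lambda$ is isometric on a finite $\ell^2$-sum of copies of $E$, and the modulus of this sum is at most $\Delta_E$. By Lemma \ref{lem:transfer}, we have $\alpha_\rho(X_i,X_{i'})\leq\delta_d$ for all $i,i'$. Shapiro's lemma and Theorem \ref{thm:exact} now give
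\[
  H^j(\Gamma,\pi)=H^j(\Lambda,\rho)=0\qquad(1\leq j\leq d-1).\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:unitary}]
All Hilbert spaces satisfy $\Delta_E(\varepsilon)\leq\varepsilon$. So a single $p_0$ in Theorem \ref{thm:banach} works for all of them.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:stable}]
By the criterion of \cite{DGLT}, in the form given in \cite{LO}, a finitely presented group is $q$-Schatten stable if its second cohomology vanishes for all isometric representations on ultraproducts of the spaces $(M_n(\C),\|\cdot\|_q)$. By \eqref{eq:interpolation}, there is a $\theta>0$ such that these ultraproducts satisfy $\Delta_E(\varepsilon)\leq\varepsilon^\theta$ for all $\varepsilon\leq1$ and all $q\in[q_0,q_1]$. Hilbert spaces satisfy this bound too. Since $d\geq3$, Theorem \ref{thm:banach} shows that $\Gamma_p$ has the required properties for large $p$.
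\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:CM}]
Let $Y$ be given by Theorem \ref{thm:complexes} with $k\geq r+3$. The Stanley--Reisner ring of a flag complex has $N_r$ if and only if the complex has no induced cycle of length between $4$ and $r+2$ \cite[Theorem 2.1]{EGHP}. So $\Q[Y]$ has $N_r$.

By Reisner's criterion, $\Q[Y]$ is Cohen--Macaulay if the reduced rational cohomology of $Y$ and of each link vanishes below its dimension. This holds by Theorem \ref{thm:complexes}(ii). By Hochster's formula, the regularity of $\Q[Y]$ is the largest $j+1$ such that some induced subcomplex has non-zero reduced rational cohomology in degree $j$. By \eqref{eq:top}, it equals $d+1$. Both classical results can be found in \cite{MS}.
\end{proof}

The complexes $Y$ for different values of $M$ have the same links, but Theorem \ref{thm:acyclic} only controls cycles of bounded length. Our method therefore does not answer the following question.

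\begin{qst}
Is there, for every $n$, an infinite residually finite hyperbolic group with property $[\mathrm{T}_n]$?
\end{qst}

\end{document}
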